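\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\jj}{\mathfrak j}
\newcommand{\uu}{\mathfrak u}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Stable Stems via Topological Automorphic Forms}
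\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that topological automorphic forms, together with their Hecke operators at one auxiliary prime, detect all stable homotopy groups of spheres. In any given range of stems, the $p$-complete sphere injects into a Behrens--Lawson spectrum $Q$ for $U(n-1,1)$ as soon as $n$ is large, and it is a retract of a product of such spectra. The detection takes place near a single CM point. There, a torus and a finite cyclic group acting on an infinitesimal neighborhood reproduce the Adams--Novikov spectral sequence in a range that grows with the height.
\end{abstract}

\section{Introduction}

One of the main reasons for building cohomology theories out of algebraic geometry is the hope of seeing the stable homotopy groups of spheres through them. A complex oriented theory sees no positive stem by itself, so its symmetries have to be taken into account. At height one these are the Adams operations, which lead to the image of $J$ \cite{Adams}. At height two they are the isogenies of elliptic curves. For $p\geq5$, Behrens showed that the resulting spectrum $Q(\ell)$ detects the divided $\alpha$- and $\beta$-families \cite{Behrens}; the $f$-invariant of Laures \cite{Laures} is a close relative.

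Behrens and Lawson \cite{BL} carried this construction to every height $n$. They attached spectra of topological automorphic forms to Shimura varieties of type $U(n-1,1)$ and, taking homotopy fixed points for the Hecke action at a prime $\ell\neq p$, obtained a spectrum $Q$ which is meant to play the role of the $J$-spectrum. Von Bodecker and Thyssen \cite{BT} made the height three theory explicit by means of Picard curves, and related it to height two by restriction to a smaller Shimura variety.

This leaves the question of what these theories detect. The arithmetic groups behind $Q$ have virtual cohomological dimension at most $n$, against $n^2$ for the Morava stabilizer group, so one might expect a good part of the sphere to be lost. We know of no earlier detection theorem for $Q$ beyond height two.
\bigskip

In this paper we show that nothing is lost if the height is allowed to grow. We write $\Sph_p$ for the $p$-complete sphere and $Q(\VV,K^\ell)$ for the spectrum attached to a hermitian space $\VV$ and a level $K^\ell$ away from $p\ell$; see Section \ref{SecTAF}.

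\begin{introthm}\label{ThmA}
Let $\KK$ be an imaginary quadratic field, $p$ a prime which splits in $\KK$, and $\ell\neq p$ a second prime.
\begin{itemize}
\item[i)] For every $d$ there is an $n_0$ with the following property. For each hermitian space $\VV$ over $\KK$ of signature $(n-1,1)$ with $n\geq n_0$, there is a level $K^\ell$ such that the Hurewicz map
\[
\pi_i\Sph_p\longrightarrow\pi_iQ(\VV,K^\ell)
\]
is injective for all $i\leq d$.
\item[ii)] The sphere $\Sph_p$ is a retract of a countable product of spectra $Q(\VV,K^\ell)$.
\end{itemize}
\end{introthm}

Every prime, including $2$, splits in some $\KK$. For the Eisenstein integers, which are used in \cite{BT}, the theorem covers all $p\equiv1\bmod3$. The form of ii) is modeled on a consequence of the chromatic splitting conjecture noted by Hovey \cite{Hovey}.
\bigskip

Theorem \ref{ThmA} is deduced from a local statement which holds at every prime. Put $\FF=\overline{\FF}_p$ and $W=W(\FF)$. For an integer $f$, let $E=E(f)$ be Morava $E$-theory over $\FF$ of height
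\[
N=f(p^f-1),
\]
and let $\mm\subset E_0$ be the maximal ideal. We construct a group $\Gamma_f=T\rtimes\mu$ acting on $E$, where $T$ is \emph{abelian} and $\mu$ is cyclic of order prime to $p$.

We shall let first $f$ and then a second parameter $a$ tend to infinity. Consider systems of abelian groups $G_{f,a}$ with transition maps $G_{f,a+1}\to G_{f,a}$. Call such a system \emph{negligible} if for every $a$ there is an $a'\geq a$ such that $G_{f,a'}\to G_{f,a}$ is zero for all sufficiently large $f$. Negligible systems form a Serre class. A map with negligible kernel and cokernel will be called an \emph{asymptotic isomorphism}.

\begin{introthm}\label{ThmB}
For all $s\geq0$ and $k\in\ZZ$, the canonical map
\[
\FF\otimes\Ext^{s,2k}_{BP_*BP}(BP_*,BP_*/p)\longrightarrow H^s\big(\Gamma_f;E_{2k}/(p,\mm^a)\big)
\]
is an asymptotic isomorphism.
\end{introthm}

Injectivity alone would not be enough for Theorem \ref{ThmA}, since additional classes could support new differentials. As there are no additional classes, the statement lifts to spectra.

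\begin{introthm}\label{ThmC}
There are towers of $\Gamma_f$-spectra $Y_a$ under $E$, with $\pi_iY_a=E_i/\mm^{a-i}$, such that the following holds for every finite spectrum $X$, every $c\geq1$ and every $d\in\ZZ$.
\begin{itemize}
\item[i)] The map $W\otimes\pi_d(X/p^c)\to\pi_d(X/p^c\wedge Y_a^{h\Gamma_f})$ is an asymptotic isomorphism.
\item[ii)] The map $\pi_d(X/p^c)\to\pi_d(X/p^c\wedge E^{hT})$ is injective for all large $f$.
\end{itemize}
\end{introthm}
\bigskip

Let us explain how an abelian group can see so much. The group $T$ acts through the units of a highly ramified field. At the closed point of Lubin--Tate space it fixes a long jet of the coordinate, so the information lies in the infinitesimal neighborhoods of that point. Consider the space of deformations equipped with such a jet, and its map to the space of truncated formal group laws. The cotangent space of the fiber is a sum of modules $\FF[x]/x^e$, on which $T$ acts by multiplication. Exterior powers of $\FF[\![x]\!]$ are free of rank one over the symmetric functions, and this forces their $T$-cohomology into strictly positive weights. The group $\mu$ removes these weights. Hence the fiber has the cohomology of a point, and what remains is the cohomology of the moduli of formal groups.

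Several ingredients are classical. Detecting classes on a subgroup of the stabilizer group is the method of Ravenel \cite{RavArf} and Hill--Hopkins--Ravenel \cite{HHR}, who use finite subgroups. The action on Lubin--Tate space was analyzed through Cartier theory by Devinatz and Hopkins \cite{DH}. The separation of weights by counting $p$-adic digits goes back to Quillen \cite{Quillen} and to the theory of generic cohomology \cite{CPSK}.

Note that our heights are very large compared with the stem, and we give no explicit value of $n_0$. We also make no claim about the Hurewicz image of TAF without Hecke operators.

\section{Some CM points on unitary Shimura varieties}

Throughout, group cohomology and homotopy fixed points refer to discrete groups, except in the definition of $Q$.

\subsection{TAF and Hecke operators}\label{SecTAF}

Let $p=\uu\bar\uu$ in $\KK$, and let $\VV$ be a hermitian space of signature $(n-1,1)$, with unitary group $U$ and similitude group $GU$. For a compact open subgroup $K\subset GU(\mathbb A^{p,\infty})$, the Shimura stack $Sh(K)$ over $\ZZ_p$ classifies the following data up to prime-to-$p$ isogeny: an abelian $n$-fold $A$, an action of $\OO_\KK$ for which $A[\uu^\infty]$ has dimension one, a compatible prime-to-$p$ polarization, and a $K$-orbit of similitudes $\eta$ between $\VV\otimes\mathbb A^{p,\infty}$ and the rational prime-to-$p$ Tate module of $A$.

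By Serre--Tate theory, deforming such an object is the same as deforming $A[\uu^\infty]$. Lurie's theorem \cite[Theorem 8.1.4]{BL}, proved in \cite{Davies} using \cite{Lurie}, therefore provides a sheaf of $E_\infty$-rings on the $p$-completion of $Sh(K)$, with global sections $TAF(K)$. The construction is functorial in the base and its $p$-divisible group. In particular, $GU(\mathbb A^{p,\infty})$ acts smoothly on
\[
TAF_\infty=\mathop{\mathrm{colim}}_K TAF(K).
\]
Let $GU^1(\QQ_\ell)$ be the group of similitudes whose multiplier is a unit. For a compact open subgroup $K^\ell\subset GU(\mathbb A^{p,\ell,\infty})$, Behrens and Lawson form the smooth homotopy fixed points
\[
Q(\VV,K^\ell)=TAF_\infty^{\,h(K^\ell\times GU^1(\QQ_\ell))}.
\]
The Bruhat--Tits building expresses this spectrum as a finite limit of spectra $TAF(K)$ \cite[Chapter 13]{BL}, so it is $p$-complete. Any homomorphism $\Lambda\to K^\ell\times U(\QQ_\ell)$ from a discrete group induces a unital map $Q(\VV,K^\ell)\to TAF_\infty^{h\Lambda}$.

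\subsection{Reduction of height}

Let $(A,\eta)$ be an $\FF$-point of $\lim_KSh(K)$. There is a canonical splitting $A[\uu^\infty]=G_0\times G^{\text{\'et}}$, where $G_0$ is a one-dimensional formal group of some height $N\leq n$. Let $\Lambda$ be a group acting on $A$ by prime-to-$p$ quasi-isogenies which preserve the $\OO_\KK$-action and the polarization. It acts on $G_0$, and through $\eta$ it maps to $U(\mathbb A^{p,\infty})$. The following lemma is a local counterpart of the restriction maps of \cite{BT}.

\begin{lem}\label{LemEval}
There is a $\Lambda$-equivariant map of $E_\infty$-rings from $TAF_\infty$ to the Morava $E$-theory of $G_0$.
\end{lem}

\begin{proof}
We may restrict to those $K$ for which $Sh(K)$ is a scheme. By Serre--Tate theory, the universal deformation space of $A[\uu^\infty]$ maps to all these $Sh(K)$. The maps are formally \'etale, and they are compatible with the $p$-divisible groups and with the action of $\Lambda$. By functoriality we obtain an equivariant map from $TAF_\infty$ to the ring $R^{or}(A[\uu^\infty])$ which Lurie's theorem attaches to the deformation space.

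By construction \cite[Sections 3 and 6]{Lurie}, $R^{or}(G)$ classifies orientations of the identity component of the universal spectral deformation of $G$, and $R^{or}(G_0)$ is Morava $E$-theory. Adding the unique lift of $G^{\text{\'et}}$ turns a spectral deformation of $G_0$ into one of $A[\uu^\infty]$ with the same identity component. This defines a map $R^{or}(A[\uu^\infty])\to R^{or}(G_0)$, which is natural in $G_0$ and $G^{\text{\'et}}$, hence equivariant.
\end{proof}

\subsection{Points with many commuting isogenies}

\begin{prop}\label{PropCM}
Let $M/\QQ_p$ be an extension of degree $N$, with group of principal units $U^1_M$. There is an $n_0$ such that, for every $\VV$ of signature $(n-1,1)$ with $n\geq n_0$, there are a point $(A,\eta)$ and an action of $\Lambda=\ZZ^h$ as above with the following properties.
\begin{itemize}
\item[i)] The formal group $G_0$ has height $N$ and carries an action of $\OO_M$. The group $\Lambda$ acts on it through a homomorphism $\Lambda\to U^1_M$ with dense image.
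\item[ii)] The image of $\Lambda$ lies in $K^\ell\times U(\QQ_\ell)$ for some compact open $K^\ell$.
\end{itemize}
\end{prop}

\begin{proof}
By Krasner's lemma and weak approximation, $M$ contains a dense totally real number field $L_0$. Choose topological generators $g_1,\dots,g_h\neq\pm1$ of $U^1_M$. By strong approximation there are $c_i\in\OO_{L_0}[1/\ell]$ which have absolute value less than $2$ at all real places and are as close to $g_i+g_i^{-1}$ in $M$ as we please. The polynomial $Z^2-c_iZ+1$ then has a root $z_i\in M$ close to $g_i$. Since the Frattini subgroup of $U^1_M$ is open, we can arrange that the $z_i$ are again topological generators.

Embed $\KK$ in $\QQ_p$ through $\uu$, and put $L=\KK L_0(z_1,\dots,z_h)\subset M$. This is a compositum of CM fields, hence a CM field. It has a place $\pp\mid\uu$ with $L_\pp=M$, and
\[
z_i\in\OO_L[1/\ell],\qquad z_i\bar z_i=1.
\]
Let $n_1=[L:\KK]$ and fix an isomorphism $\CC\cong\overline\QQ_p$. There are $n_1$ embeddings of $L$ which induce $\uu$ on $\KK$. Let $\Phi$ be the CM type consisting of one which induces $\pp$, and of the conjugates of the other $n_1-1$. Put $A_1=\CC^\Phi/\OO_L$. All places above $p$ of the maximal real subfield split in $L$. By weak approximation there is thus a totally imaginary $\varpi\in L$ which has the signs prescribed by $\Phi$ and generates the inverse different at $p$. After clearing denominators, the form $\mathrm{Tr}(\varpi y\bar y')$ is a prime-to-$p$ polarization of $A_1$, and it is preserved by the $z_i$.

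For $n\geq n_0=n_1+1$, let $A$ be the product of $A_1$ with $n-n_1$ copies of the elliptic curve $\CC/\OO_\KK$, on whose Lie algebra $\KK$ acts through $\bar\uu$. We use the product polarization, with the last factor multiplied by a positive integer $b$. Then $H_1(A;\QQ)$ is a hermitian space of signature $(n-1,1)$. Such spaces are classified by their determinant modulo norms from $\KK$, so we can choose $b$ with $H_1(A;\QQ)\cong\VV$. Since $p$ splits, $b$ can be taken prime to $p$. The isomorphism provides $\eta$. Having complex multiplication, $A$ is defined over a number field and has potentially good reduction. This gives the desired $\FF$-point.

By the choice of $\Phi$, the group $A[\uu^\infty]$ is the product of $A_1[\pp^\infty]$, which has dimension one and height $N$, and an \'etale group. The height of the \'etale quotient of $A_1[\pp^\infty]$ is smaller than $N$, and it is divisible by $N$ because $\OO_M$ acts. Hence $G_0=A_1[\pp^\infty]$. Let the $i$-th generator of $\Lambda$ act by $z_i$ on $A_1$ and trivially on the elliptic curves. This proves i). For ii), take $K^\ell$ to be the stabilizer of the integral Tate module away from $p\ell$.
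\end{proof}

\section{The Adams--Novikov $E_2$-Term via a Torus}

\subsection{Geometry near the Closed Point}

Fix $f\geq2$ and put
\[
q=p^f,\qquad e=q-1,\qquad N=ef.
\]
Since $q^j\equiv1+je\bmod e^2$, the integer $e^2$ divides $p^N-1$.

\subsubsection*{Cartier modules}

We use the Cartier module of $p$-typical curves of a formal group \cite{Zink}. Over an $\FF$-algebra its operators satisfy
\[
FV=VF=p,\qquad F[y]=[y^p]F,\qquad [y]V=V[y^p].
\]
A $V$-basis $\gamma$ is the same thing as a $p$-typical coordinate. It satisfies a unique equation $F\gamma=\sum_{i\geq1}V^{i-1}[v_i]\gamma$, and any other $V$-basis has a unique expansion $\sum_{i\geq0}V^i[t_i]\gamma$ with $t_0$ invertible. For $t_0=1$, the $v_i$ and $t_i$ are the usual generators of $BP_*BP/p$.

Over $\FF$ there is a unique formal group $G_0$ of height $N$ up to isomorphism. It has a standard $V$-basis $\bar\gamma$ with $F\bar\gamma=V^{N-1}\bar\gamma$. Its endomorphism ring $\OO_D$ is the maximal order in a division algebra $D$. It is generated by $\Pi\colon\bar\gamma\mapsto V\bar\gamma$ and the roots of unity $\xi\colon\bar\gamma\mapsto[\xi]\bar\gamma$, $\xi\in\mu_{p^N-1}$, where $\Pi^N=p$ and $\Pi\xi=\xi^p\Pi$. The ring $E_0/p$ is a power series ring on the constants $v_1,\dots,v_{N-1}$ of a lift of $\bar\gamma$ to the universal deformation. The group $\OO_D^\times$ acts by changing the identification of the special fiber with $G_0$.

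\subsubsection*{The group $\Gamma_f$}

The subalgebra
\[
M=\QQ_p(\mu_e,\Pi^f)\subset D
\]
is a field with residue degree $f$ and ramification index $e$. Let $\mu=\mu_{e^2}\subset\OO_D^\times$. For $\xi\in\mu$ we have $\xi\Pi^f\xi^{-1}=\xi^{-e}\Pi^f$, so conjugation by $\mu$ permutes the principal units $1-\zeta\Pi^f$, $\zeta\in\mu_e$. Let $T_0$ be the free $\ZZ_p$-module on symbols $g_\zeta$, $\zeta\in\mu_e$, permuted in the same way. We obtain a $\mu$-equivariant homomorphism
\[
T_0\longrightarrow U^1_M,\qquad g_\zeta\longmapsto1-\zeta\Pi^f.
\]
Let $\Xi\subset\ZZ/e$ be the set of sums of at least one and at most $\sqrt f$ powers of $p$. It is stable under multiplication by $p$. Hence there is a $\mu$-stable direct summand $T\subset T_0$ such that $\FF\otimes T$ has the basis $\sum_\zeta\zeta^{-w}\otimes g_\zeta$, $w\in\Xi$.

\begin{df}
We put $\Gamma=\Gamma_f=T\rtimes\mu$ and let it act on $E$ through $\OO_D^\times$. A vector has \emph{weight} $w\in\ZZ/e^2$ if every $\xi\in\mu$ multiplies it by $\xi^w$.
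\end{df}

\subsubsection*{Frames}

A \emph{frame} of a formal group is a $V$-basis modulo the image of $V^f$. The constants $v_1,\dots,v_{f-1}$ depend only on the frame, and two frames are related by constants $t_0,\dots,t_{f-1}$.

Let $R^r$ be the $E_0/p$-algebra which classifies $r+1$ frames $\gamma_0,\dots,\gamma_r$ of the universal deformation. The constants of $\gamma_0$ and those relating consecutive frames generate a subalgebra
\[
C^r=\FF[v_1,\dots,v_{f-1}]\otimes\FF[t_0^{\pm1},t_1,\dots,t_{f-1}]^{\otimes r}\subset R^r,
\]
and $R^r=R^0\otimes_{C^0}C^r$. The frame $\gamma_0$ determines a generator $\omega$ of the cotangent line of the formal group. We put
\[
R^r(k)=R^r\otimes_{E_0}E_{2k}=R^r\omega^k,\qquad C^r(k)=C^r\omega^k.
\]
Omitting and repeating frames makes these into cosimplicial modules.

Let $\nn\subset R^r$ be the maximal ideal of the point at which the formal group is $G_0$ and all frames are standard. Its intersection $\jj$ with $C^r$ is generated by the $v_i$, the $t_i$ with $i\geq1$, and the elements $t_0-1$.

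The group $T$ acts on $R^r(k)$, trivially on $C^r(k)$. It preserves $\nn$, because $U^1_M$ fixes the standard frame. An element $\xi\in\mu$ changes the standard frame to $[\xi]\bar\gamma$. We therefore let it act by its natural action combined with the substitution $\gamma_i\mapsto[\xi]\gamma_i$ for all $i$. This defines an action of $\Gamma$ which preserves $\nn$ and extends the usual action on $E_{2k}/p$. On $C^r(k)$ the group $\mu$ now acts through the $\ZZ$-grading
\[
|v_i|=|t_i|=p^i-1,\qquad|\omega|=-1.
\]
We write $C^r(k)_0$ for the part of degree zero.

\subsubsection*{The relative cotangent space}

The local rings at $\jj$ and $\nn$ are regular, and $\jj/\jj^2\to\nn/\nn^2$ is injective. The cokernel $\bar P$ does not depend on $r$. For $0\leq i<f$, define a $T_0\rtimes\mu$-module
\begin{equation}\label{EqP}
P_i=\FF[\![x]\!],\qquad g_\zeta\text{ acts as }1-\zeta^{p^i}x,\qquad x^j\text{ has weight }p^i-1-jp^ie.
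\end{equation}
Put $P=\bigoplus_iP_i$. Note that multiplication by $x^e$ is equivariant.

\begin{prop}\label{PropCotangent}
There is an isomorphism of $\Gamma$-modules $\bar P\cong P/x^eP$.
\end{prop}

\begin{proof}
The dual of $\bar P$ consists of the deformations over $\FF[\epsilon]/\epsilon^2$ with a frame which lifts the standard one and has $v_1=\dots=v_{f-1}=0$. Represent the frame by a $V$-basis $\gamma$ lifting $\bar\gamma$. Then
\[
(F-V^{N-1})\gamma=\sum_{l\geq f}V^{l-1}[\epsilon\delta_l]\gamma,
\]
and every sequence $\delta_l\in\FF$ occurs. We have $F[\epsilon]=0=[\epsilon]V$. Hence passing to another representative $\gamma+\sum_{i\geq f}V^i[\epsilon y_i]\gamma$ subtracts $y_i$ from $\delta_{N+i}$ and changes nothing else. It follows that $\delta_f,\dots,\delta_{N+f-1}$ form a basis of $\bar P$.

The element $\xi\in\mu$ replaces $\gamma$ by $[\xi]\gamma$, so $\delta_l$ has weight $p^l-1$. The element $g_\zeta$ leaves the frame unchanged, but the representative lifting $\bar\gamma$ becomes $(1-V^f[\zeta])\gamma$. From
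\[
(F-V^{N-1})(1-V^f[\zeta])=(1-V^f[\zeta^p])(F-V^{N-1})
\]
we read off
\[
g_\zeta(\delta_l)=\delta_l-\zeta^{p^l}\delta_{l-f},
\]
where $\delta_l=0$ for $l<f$. Now send $x^j\in P_i$ to $\delta_{N+i-jf}$, for $0\leq j<e$. The weights match because $p^{N+i-jf}\equiv p^i(1-je)\bmod e^2$.
\end{proof}

\subsection{Weights}

\subsubsection*{Koszul complexes}

Tensor, symmetric and exterior powers of $P$ are understood to be completed. The module $P_{i_1}\otimes\dots\otimes P_{i_m}$ is the ring $\FF[\![x_1,\dots,x_m]\!]$, on which $g_\zeta$ acts as multiplication by
\begin{equation}\label{EqProduct}
\prod_{\alpha=1}^m\big(1-\zeta^{p^{i_\alpha}}x_\alpha\big).
\end{equation}
The completed group algebra $\FF[\![T_0]\!]$ is a power series ring on the elements
\[
X_w=\sum_{\zeta\in\mu_e}\zeta^{-w}(g_\zeta-1),\qquad w\in\ZZ/e,
\]
and $X_w$ has weight $-ew$. Suppose that $m\leq\sqrt f$. Expanding \eqref{EqProduct}, we see that $X_w$ acts as zero on $P^{\otimes m}$ unless $w\in\Xi$. By the definition of $T$, the map
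\[
\FF[\![T]\!]\longrightarrow\FF[\![T_0]\!]/(X_w:w\notin\Xi)
\]
is an isomorphism on cotangent spaces, hence an isomorphism.

The discrete and continuous cohomology of $T$ agree for trivial coefficients $\FF$, both being the exterior algebra on $\mathrm{Hom}(T,\FF)$. They therefore agree for unipotent coefficients. We obtain a $\mu$-equivariant isomorphism
\[
H^*(T;\Sym^m\bar P)\cong H^*(X;\Sym^m\bar P).
\]
Here $H^*(X;-)$ is the cohomology of the Koszul complex of the operators $X_w$, $w\in\Xi$. Its exterior generators $\theta_w$ have weight $ew$.

\begin{lem}\label{LemFinite}
Let $1\leq m\leq\sqrt f$ and $2^m<e$. The ideal of $\FF[\![x_1,\dots,x_m]\!]$ generated by the images of the $X_w$, $w\in\Xi$, contains $x_\alpha^{2^m}$ for all $\alpha$.
\end{lem}

\begin{proof}
In the quotient ring all $X_w$ vanish, so \eqref{EqProduct} equals $1$ for every $\zeta\in\mu_e$. Inverting the first factor gives
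\[
(1-x_1^e)^{-1}\sum_{j=0}^{e-1}\zeta^{jp^{i_1}}x_1^j=\prod_{\alpha=2}^m\big(1-\zeta^{p^{i_\alpha}}x_\alpha\big).
\]
Regard both sides as functions of $\zeta$. The characters on the left are pairwise distinct, whereas at most $2^{m-1}$ characters occur on the right. By the independence of characters, $x_1^j=0$ for some $j\leq2^{m-1}$. The same applies to each $x_\alpha$.
\end{proof}

The point of the lemma is that the exponent does not depend on $f$. We come to the main computation.

\begin{prop}\label{PropWeights}
Let $0\leq m\leq\sqrt f$ and $2^m<e$. Every weight occurring in $H^s(T;\Sym^m\bar P)$ has the form
\[
\sum_{\alpha=1}^m(p^{i_\alpha}-1)+e\sum_{\beta=1}^bp^{j_\beta},\qquad0\leq i_\alpha,j_\beta<f,
\]
where $b\leq s\sqrt f+m^32^m$, and $b\geq1$ unless $m=s=0$.
\end{prop}

\begin{proof}
For $m=0$ the cohomology is the exterior algebra on the $\theta_w$, and the claim follows from the definition of $\Xi$. Let $m\geq1$.

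The Koszul complex of the subspace $x^eP\subset P$ is a left resolution of $\Sym^m\bar P$ whose $j$-th term is isomorphic to $\bigwedge^jP\otimes\Sym^{m-j}P$. For $l\geq1$ there is also the exact Koszul complex
\[
\textstyle 0\to\bigwedge^lP\to\dots\to P\otimes\Sym^{l-1}P\to\Sym^lP\to0.
\]
We apply it repeatedly to eliminate all symmetric powers, and then decompose $P$ into the $P_i$. The long exact sequences show that every weight of $H^s(X;\Sym^m\bar P)$ occurs in $H^{s'}(X;Z)$ for some $s'\leq s+m$ and some module
\[
\textstyle Z=\bigotimes_\nu\bigwedge^{l_\nu}P_{i_\nu},\qquad l_\nu\geq1,\quad\sum_\nu l_\nu=m.
\]

Antisymmetrization embeds $Z$ in $\FF[\![x_1,\dots,x_m]\!]$, with the variables grouped into blocks of sizes $l_\nu$. Let $\sigma_{\nu,j}$, $1\leq j\leq l_\nu$, be the elementary symmetric functions of the $\nu$-th block, and let $\Delta_\nu$ be its Vandermonde determinant. Since the Schur functions form a basis of the symmetric functions, $Z$ is free of rank one over $B=\FF[\![\sigma_{\nu,j}]\!]$, with generator $\prod_\nu\Delta_\nu$. The $X_w$ act through elements of $B$. As $B$ is a direct summand of $\FF[\![x_1,\dots,x_m]\!]$ as a $B$-module, Lemma \ref{LemFinite} shows that the ideal of $B$ which they generate contains $\sigma_{\nu,j}^c$ for $c=m2^m$.

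An element $y$ of this ideal annihilates the Koszul cohomology of every $B$-module $Z'$. If $y$ is injective on $Z'$, the connecting map
\[
H^{s'-1}(X;y^{-1}Z'/Z')\longrightarrow H^{s'}(X;Z')
\]
is therefore surjective. Apply this successively to the $m$ elements $\sigma_{\nu,j}^c$. We find that $H^{s'}(X;Z)$ is a $\mu$-equivariant quotient of $H^{s'-m}(X;Z'')$, where $Z''$ has the basis
\[
\prod_\nu\Big(\Delta_\nu\prod_{j=1}^{l_\nu}\sigma_{\nu,j}^{-c_{\nu,j}}\Big),\qquad1\leq c_{\nu,j}\leq c.
\]
The $\nu$-th factor is homogeneous of degree $-d_\nu$ in its variables, where
\[
d_\nu=\sum_jjc_{\nu,j}-\binom{l_\nu}{2}\ \geq\ \binom{l_\nu+1}{2}-\binom{l_\nu}{2}=l_\nu>0.
\]
Moreover, $\sum_\nu d_\nu\leq m^2c=m^32^m$. By \eqref{EqP}, the weight of the basis element is
\[
\sum_\nu l_\nu(p^{i_\nu}-1)+e\sum_\nu d_\nu p^{i_\nu}.
\]
A Koszul cochain of degree $s'-m$ involves at most $s$ generators $\theta_w$, each of which adds at most $\sqrt f$ powers of $p$ to the second sum.
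\end{proof}

\subsubsection*{Counting digits}

Weights are only defined modulo $e^2$. The next lemma shows that positivity nevertheless makes sense for short sums of powers of $p$.

\begin{lem}\label{LemDigits}
Suppose that $m+b<f$, that $|k|<e$, and that
\[
\sum_{\alpha=1}^m(p^{i_\alpha}-1)+e\sum_{\beta=1}^bp^{j_\beta}\equiv k\mod e^2
\]
with $0\leq i_\alpha,j_\beta<f$. Then $b=0$, and $\sum_\alpha(p^{i_\alpha}-1)=k$ holds in $\ZZ$.
\end{lem}

\begin{proof}
We have $\sum_\alpha(p^{i_\alpha}-1)-k=ce$ for an integer $c$ with $0\leq c\leq m$. Hence $c+\sum_\beta p^{j_\beta}$ is divisible by $e$, and it is a sum of fewer than $f$ powers of $p$. We have to show that this sum is empty.

Otherwise, reduce exponents modulo $f$ and replace $p$ equal powers by the next one, for as long as possible. This preserves the class modulo $e$ and does not increase the number of terms. We arrive at the base $p$ expansion of an integer between $1$ and $e$, which must be $e$. But the digit sum of $e$ is $(p-1)f\geq f$.
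\end{proof}

\subsection{Comparison with the Cobar Complex}

\begin{prop}\label{PropCompare}
Fix $s$, $k$ and $a$. For all large $f$, the maps
\[
C^\bullet(k)_0\longrightarrow R^\bullet(k)\longleftarrow E_{2k}/p
\]
induce an isomorphism
\[
H^s\big((C^\bullet(k)/\jj^a)_0\big)\cong H^s\big(\Gamma;E_{2k}/(p,\mm^a)\big).
\]
\end{prop}

\begin{proof}
Take $f$ so large that $a\leq\sqrt f$, $2^a<e$, $|k|<e$ and $a+s\sqrt f+a^32^a<f$.

The cosimplicial ring $R^\bullet$ is the Amitsur complex of $E_0/p\to R^0$. A lift of the standard frame to the universal deformation gives an extra codegeneracy which respects the maximal ideals. Hence $R^\bullet(k)/\nn^a$ is a resolution of the $\Gamma$-module $E_{2k}/(p,\mm^a)$.

The map $C^r(k)/\jj^a\to R^r(k)/\nn^a$ is injective, and its cokernel has a finite filtration with quotients
\[
\Sym^{m'}(\jj/\jj^2)\otimes\Sym^m\bar P\cdot\omega^k,\qquad m\geq1,\quad m+m'<a.
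\]
The group $T$ acts trivially on $\jj/\jj^2$ and on $\omega$. The weights of $\jj/\jj^2$ are of the form $p^i-1$ with $0\leq i<f$. Since $\Gamma$-cohomology is the weight zero part of $T$-cohomology, Proposition \ref{PropWeights} and Lemma \ref{LemDigits} show that these quotients have no $\Gamma$-cohomology in degrees at most $s$.

The submodule $C^r(k)/\jj^a$ is filtered by the same expressions with $m=0$. The same two results show that its $\Gamma$-cohomology vanishes in degrees $1,\dots,s$, and that its invariants are exactly its part of degree zero. Thus, for all $r$,
\[
H^i(\Gamma;R^r(k)/\nn^a)=\begin{cases}(C^r(k)/\jj^a)_0,&i=0,\\0,&1\leq i\leq s.\end{cases}
\]
The hypercohomology spectral sequence now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $\Omega^\bullet$ be the part of internal degree $2k$ of the unreduced cobar complex of $BP_*/p$, tensored with $\FF$. For $e>k$ it involves only the generators $v_i$ and $t_i$ with $i<f$.

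Given $r+1$ frames, we can rescale them so that they have a common tangent vector, and record the ratios $t_0$ separately. An element of $\Omega^r$, evaluated on the rescaled frames, gives a section of the $k$-th power of the cotangent line which does not depend on the common tangent vector. This yields an isomorphism of cosimplicial modules
\[
C^\bullet(k)_0\cong\Omega^\bullet\otimes\OO(\mathbb G_m^{\,\bullet}),
\]
where the second factor is the cobar complex of $\mathbb G_m$. In particular, $C^\bullet(k)_0$ and its $\jj$-adic filtration do not depend on $f$.

Each $\Omega^r$ is finite dimensional. In each cosimplicial degree, the $\jj$-adic filtration is therefore cofinal with the filtration by the ideals generated by the elements $t_0^{p^c}-1$, $c\geq0$. The quotients for the latter filtration are $\Omega^\bullet\otimes\OO(\mu_{p^c}^{\,\bullet})$. The group scheme $\mu_{p^c}$ has no higher cohomology, so by the Eilenberg--Zilber theorem these quotients have the cohomology of $\Omega^\bullet$. Consequently,
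\[
H^s(\Omega^\bullet)\longrightarrow\big\{H^s\big((C^\bullet(k)/\jj^a)_0\big)\big\}_a
\]
is a pro-isomorphism which is independent of $f$. By Proposition \ref{PropCompare}, its composite to $H^s(\Gamma;E_{2k}/(p,\mm^a))$ is an asymptotic isomorphism.

It remains to identify this composite with the canonical map. That map is induced by the same diagram $\Omega^\bullet\to R^\bullet(k)\leftarrow E_{2k}/p$, but with the unmodified action of $\mu$ on frames. The two maps thus agree after restriction to $T$, and this restriction is injective.
\end{proof}

\begin{rmk}
The simplest example is $\alpha_1$, which is represented by $t_1$. It vanishes at the closed point and first appears for $a=2$, as the class of the extension of $T$-modules
\[
0\to xP_1/x^{e}P_1\to P_1/x^eP_1\to\FF\to0.
\]
\end{rmk}

\section{Stable Stems via TAF}

\subsection{Infinitesimal Neighborhoods in Spectra}

To use Theorem \ref{ThmB} in topology we need an equivariant realization of the $\mm$-adic filtration. We put $\mm^a=E_0$ for $a\leq0$.

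\begin{lem}\label{LemTower}
There is a tower of spectra $Y_a$ with $\Gamma$-action, and compatible equivariant maps $E\to Y_a$, which identify $\pi_iY_a$ with $E_i/\mm^{a-i}$.
\end{lem}

\begin{proof}
Let $\kappa$ be the quotient of $E$ by a regular system of parameters of $E_0$. It admits the structure of an associative $E$-algebra \cite{Angeltveit}. By Baker and Lazarev \cite{BakerLazarev}, the $\kappa$-based Adams spectral sequence of $E$ in $E$-modules has
\[
E_2^{s,t}=\mm^sE_{t-s}/\mm^{s+1}E_{t-s}.
\]
It collapses, being concentrated in even stems, and it induces the $\mm$-adic filtration on $E_*$.

Let $B=\prod_{g\in\Gamma}g^*\kappa$ be the coinduced algebra, which is an associative algebra in $\Gamma$-equivariant $E$-modules. Every $E$-module with homotopy $E_*/\mm$ is equivalent to $\kappa$. As an $E$-module, $B$ is thus a product of copies of $\kappa$, hence a nonempty sum of copies of $\kappa$. So $B$ and $\kappa$ define the same Adams resolutions, and the equivariant cosimplicial spectrum $B^{\wedge_E(\bullet+1)}$ has the spectral sequence above. Put
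\[
Y_a=\Tot\,\tau_{<a}B^{\wedge_E(\bullet+1)}.
\]
Its spectral sequence consists of the groups $E_2^{s,t}$ with $t<a$. In stem $i$ these are the groups with $s<a-i$, as claimed.
\end{proof}

\subsection{Recovering the Sphere}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By the five lemma and induction on $c$ and on the cells of $X$, it suffices to prove i) for the Moore spectrum $\Sph/p$.

The spherical Witt vectors $\Sph_W$ map to $E$ invariantly under $\OO_D^\times$ \cite[Section 5.2]{Lurie}. The orientation $BP\to E$ can be taken to be a map of associative ring spectra \cite{CM}. We obtain maps of cosimplicial spectra
\[
A^\bullet=\Sph_W\wedge BP^{\wedge(\bullet+1)}/p\longrightarrow\Map(\Gamma^\bullet,E/p)\longrightarrow\Map(\Gamma^\bullet,Y_a/p)=Z_a^\bullet,
\]
and we have to show that
\[
\varphi_a\colon W\otimes\pi_d(\Sph/p)=\pi_d\Tot A^\bullet\longrightarrow\pi_d\Tot Z_a^\bullet=\pi_d(Y_a^{h\Gamma}/p)
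\]
is an asymptotic isomorphism.

For even $i$ we have $\pi_i(Y_a/p)=E_i/(p,\mm^{a-i})$. For odd $i$ this group is the kernel of $p$ on $\pi_{i-1}Y_a$, which maps to zero at the next lower stage of the tower. By Theorem \ref{ThmB}, the map $H^s(\pi_iA^\bullet)\to H^s(\pi_iZ_a^\bullet)$ is therefore an asymptotic isomorphism for all $s$ and $i$. Fix $b$ and filter by the levelwise Postnikov towers. Only finitely many layers below $b$ affect $\pi_d$ of the totalization, so
\[
\varphi_a^b\colon\pi_d\Tot\tau_{\leq b}A^\bullet\longrightarrow\pi_d\Tot\tau_{\leq b}Z_a^\bullet
\]
is an asymptotic isomorphism by the five lemma.

The normalized cochains of $\pi_iA^\bullet$ vanish in degrees $s>i/2$. For $b\geq2d$, the maps $\varphi_a$ and $\varphi_a^b$ thus have the same source. The kernel of $\varphi_a$ lies in that of $\varphi_a^b$, so it is negligible. For the cokernel, fix $a$ and take $b\geq\max(a,2d)$. Then $Z_a^\bullet$ is $b$-truncated, so for $a'\geq a$ the transition map factors as
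\[
\mathrm{coker}\,\varphi_{a'}\longrightarrow\mathrm{coker}\,\varphi^b_{a'}\longrightarrow\mathrm{coker}\,\varphi^b_a=\mathrm{coker}\,\varphi_a.
\]
The second map is zero for a suitable $a'$ and all large $f$. This proves i).

The kernels of the maps in i) form a negligible system whose transition maps are inclusions. Hence, for some $a$, they vanish for all large $f$. For these $f$, the group $\pi_d(X/p^c)$ injects into $\pi_d(X/p^c\wedge E^{h\Gamma})$. As the order of $\mu$ is prime to $p$, the latter is the subgroup of $\mu$-invariants in $\pi_d(X/p^c\wedge E^{hT})$. This proves ii).
\end{proof}

\subsection{Topological Automorphic Forms}

It remains to realize the action of $T$ by Hecke operators.

\begin{prop}\label{PropFactor}
For every $f\geq2$ there is an $n_0$ such that, for each $\VV$ of signature $(n-1,1)$ with $n\geq n_0$, the unit $\Sph_p\to E^{hT}$ factors through $Q(\VV,K^\ell)$ for some level $K^\ell$.
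\end{prop}

\begin{proof}
Apply Proposition \ref{PropCM} to the field $M=\QQ_p(\mu_e,\Pi^f)$. By the Skolem--Noether theorem, the resulting copy of $M$ in $D=\End(G_0)\otimes\QQ$ is conjugate to the standard one. Since $\Pi$ normalizes the latter, we can conjugate by an element of $\OO_D^\times$. We may therefore assume that the two copies coincide. Lemma \ref{LemEval} gives unital maps
\[
Q(\VV,K^\ell)\longrightarrow TAF_\infty^{h\Lambda}\longrightarrow E^{h\Lambda}.
\]

The homomorphism $\Lambda\to U^1_M$ extends to a surjection from $\Lambda_p=\Lambda\otimes\ZZ_p$. The inclusion $\Lambda\to\Lambda_p$ is an isomorphism on cohomology with trivial coefficients $\FF$. Each $E_i/\mm^a$ has a finite filtration by such trivial modules, because $U^1_M$ is a pro-$p$ group acting continuously. Passing to the limit over $a$, we get $H^*(\Lambda_p;E_*)\cong H^*(\Lambda;E_*)$, and hence $E^{h\Lambda_p}\simeq E^{h\Lambda}$. Finally, $T$ is a free $\ZZ_p$-module, so $T\to U^1_M$ lifts to $\Lambda_p$. This provides a unital map $E^{h\Lambda_p}\to E^{hT}$.
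\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
For i), choose $c$ such that $p^c$ annihilates $\pi_i\Sph_p$ for $0<i\leq d$. These groups then inject into $\pi_i(\Sph/p^c)$. By Theorem \ref{ThmC} ii), there is an $f$ for which they all inject into $\pi_iE^{hT}$. The same is clear for $i=0$. Now apply Proposition \ref{PropFactor}.

For ii), choose for every $f$ a spectrum $Q_f$ as in Proposition \ref{PropFactor}. If $X$ is finite, every nonzero element of $\pi_*(X\wedge\Sph_p)$ is nonzero in $\pi_*(X/p^c)$ for some $c$. By Theorem \ref{ThmC} ii), it is then nonzero in $\pi_*(X\wedge Q_f)$ for large $f$. So the map from the fiber of
\[
\Sph_p\longrightarrow\prod_fQ_f
\]
to $\Sph_p$ is phantom. But $\Sph_p$ is the double Brown--Comenetz dual of the sphere with respect to $\ZZ/p^\infty$, and every phantom map into a Brown--Comenetz dual is null \cite{CS}. Hence the unit map admits a retraction.
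\end{proof}

\end{document}
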